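\documentclass[11pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{tikz}
\usepackage[colorlinks=true,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\Delta}
\newcommand{\PP}{\mathcal P}
\newcommand{\GG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\title{All straight segments and corners\\ in the limiting shapes of Abelian sandpiles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
For every constant background $h\le1$ we determine the normals of all
straight segments and all corners of the limiting shape of the
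single-source Abelian sandpile on $\Z^2$. Both are read from the way
a circle of radius $2-h$ crosses an Apollonian packing. Segments have
rational directions, and $(p,q)$ is normal to one whenever $p^2+q^2$
divides $3-h$. For infinitely many backgrounds, including $h=-1$ and
$h=-2$, there are infinitely many segments. The shape has no corners
at $h=0$, sixteen at $h=-3$, and infinitely many at every other $h\le1$.
\end{abstract}

\section{Introduction}\label{sec:intro}
Give every site of $\Z^2$ the same integer height $h\le2$, and raise
the height of the origin by $n$. A site of height four or more
\emph{topples}: it loses four grains and each neighbor gains one.
The process ends after finitely many steps, and the number $u_n(x)$ of
topplings at $x$, called the \emph{odometer}, does not depend on their
order \cite{BTW,Dhar,FLP}. The set $S_n=\{u_n>0\}$ has diameter of
order $\sqrt n$ \cite{LP,FLP}. We ask in which directions the limit of
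$n^{-1/2}S_n$ is flat, and where it has corners.

For $h=2$ the sets $S_n$ are squares, by a theorem of Fey-den Boer and
Redig \cite[Theorem~4.1]{FeyRedig}, so we assume $h\le1$ from now on.
Whether the limit is a regular polygon with $12-4h$ sides is
Question~6.2 of Holroyd, Levine, M\'esz\'aros, Peres, Propp and Wilson
\cite{HLMMPW}.

The rescaled odometer converges. This is due to Pegden and Smart
\cite{PS} for $h=0$ and to Bou-Rabee \cite[Theorem~9.2]{Bou} for a
class of backgrounds containing ours. Levine, Pegden and Smart
\cite{LPS} described the limiting equation by an Apollonian packing,
and built piecewise quadratic solutions in \cite{Apollonian}. For $h=0$
the positivity set of the limit has Lipschitz boundary, as shown by
Aleksanyan and Shahgholian \cite{AS}. Facets in rational directions
were found in a different lattice free boundary problem by Feldman and
Smart \cite{FS}.

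Two recent results are closest to ours. Shmalo \cite{Shmalo} showed
that a corner at which a limiting shape is exactly a sector of opening
$\alpha<\pi$ must be obtuse, with $\sin\alpha\le1/(3-h)$. This excludes
the regular polygon above, but does not say whether corners occur.
Kalinin \cite{Kalinin} proved that every subsequential limit has a
straight segment normal to each of the four coordinate directions.
Here we find all the segments and all the corners.

Put $m=2-h\ge1$ and identify $\R^2$ with $\mathbb C$. In an auxiliary
plane draw the lines $\re\zeta\in m+2\Z$ and the closed unit disks
centered at the points of $m+1+2\Z[i]$. Inscribe a disk in every
curvilinear triangle left between them, and repeat indefinitely.
Let $\PP$ be the resulting packing. Its disks have rational centers and
integer curvatures. We compare them with
\[
 \B=\{\zeta:|\zeta|\le m\}.
\]
Two tangent disks $D,D'\in\PP$ form a \emph{bridge} if both meet $\B$
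while their common point $T$ lies outside $\B$. Shrink each of them
toward $T$ until it is externally tangent to $\B$. The shrunken disks
and $\B$ enclose a curvilinear triangle. Its closed side on
$\partial\B$ is the \emph{span} of the bridge (Figure~\ref{fig:bridge}).
A \emph{corner} of a convex set is a boundary point with more than one
outer unit normal.

\begin{figure}[htbp]
 \centering
 \begin{tikzpicture}[scale=1.45,font=\small]
  \fill[black!6] (55:4) arc (55:125:4) -- cycle;
  \draw (55:4) arc (55:125:4);
  \draw (-1,4.65) circle (1);
  \draw (1,4.65) circle (1);
  \draw[dashed] (-.703,4.65) circle (.703);
  \draw[dashed] (.703,4.65) circle (.703);
  \draw[line width=2pt] (81.4:4) arc (81.4:98.6:4);
  \fill (0,4.65) circle (1.2pt) node[right] {$T$};
  \node at (-1.7,4.7) {$D$};
  \node at (1.7,4.7) {$D'$};
  \node at (0,3.55) {$\B$};
 \end{tikzpicture}
 \caption{A bridge. The shrunken disks are dashed and the span is thick.}
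 \label{fig:bridge}
\end{figure}

\begin{theorem}\label{thm:main}
For every integer $h\le1$ the sets $n^{-1/2}S_n$ converge in Hausdorff
distance to a convex body $K$ with the following properties.
\begin{enumerate}
\item[(i)] A unit vector $\nu$ is the outer normal of a nontrivial
segment of $\partial K$ if and only if a disk of $\PP$ is externally
tangent to $\B$ at $m\nu^2$ and this point is not interior to a span.
\item[(ii)] An arc of unit vectors is the set of outer normals at a
corner of $K$ if and only if $\nu\mapsto m\nu^2$ maps it onto a span
that is maximal under inclusion.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:count}
Let $h\le1$.
\begin{enumerate}
\item[(a)] All segments of $\partial K$, and both tangent rays at every
corner, have rational directions.
\item[(b)] If $p,q\in\Z$ and $p^2+q^2$ divides $3-h$, then $(p,q)$ is
normal to a segment. Diagonal segments exist exactly when $h$ is odd.
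\item[(c)] There are infinitely many segments if $2-h$ is a square, or
if $2-h=q^2+qq'+q'^2$ with coprime positive integers $q,q'$.
\item[(d)] At $h=0$ there are four segments and no corners. At $h=-3$
there are eight segments and sixteen corners. At every other height
there are infinitely many corners.
\end{enumerate}
\end{corollary}

Kalinin's segments are the case $p^2+q^2=1$ of (b). By (a) and (b), the
directions that are flat for some background are exactly the rational
ones. By (d), $K$ is never a polygon with finitely many sides.
We do not compute the lengths of the segments.

The proof rests on a global bound for the gradient of the limiting
odometer, obtained by a degree computation. A bridge gives an explicit
solution in a sector, and comparison with it forces a corner.
Conversely, a homogeneous solution at a corner traces a convex curve in
the packing, and we show that this curve must cross a bridge. To produce
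a segment we use a variant of Kalinin's quadratic barrier, with the
axis of symmetry replaced by a path to the source. To exclude a segment
we show that the odometer would be quadratic near it, and that the
gradient bound would then keep it quadratic on an unbounded set.

\section{The limiting odometer and its gradient}\label{sec:limit}
The symbol $\D$ denotes both the continuum Laplacian and the lattice
Laplacian $\sum_{z\sim x}(g(z)-g(x))$. Hessians are written $\nabla^2$.

\paragraph{Disks and matrices.}
We use the dictionary of \cite{Apollonian}. Let $M(t,\zeta)$ be the
symmetric matrix of the map $z\mapsto\frac12(tz+\zeta\bar z)$. Its
eigenvalues are $(t\pm|\zeta|)/2$, and $\nu\otimes\nu=M(1,\nu^2)$ for a
unit vector $\nu$. To a disk $D$ with center $\zeta_D$ and radius
$r_D$ assign
\[
 A_D=M(m+r_D,\zeta_D),
\]
treating points as disks of radius zero. Then $A_D\preceq A_{D'}$ means
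$D\subset D'$, and $A_D\succeq0$ means that $D$ meets $\B$. The disk $D$
is externally tangent to $\B$ at $m\nu^2$ exactly when
$A_D=(m+r_D)\,\nu\otimes\nu$.

Let $\GG$ be the set of points not interior to any disk of $\PP$, and put
\[
 \Gamma=\{M(t,\zeta):t\le m+\dist(\zeta,\GG)\}.
\]
The theorem of Levine, Pegden and Smart says that $A\in\Gamma$ if and
only if some $g:\Z^2\to\Z$ satisfies
\begin{equation}\label{witness}
 \D g\le m+1,\qquad g(z)\ge\tfrac12z^TAz-o(|z|^2).
\end{equation}
See \cite[Theorems~1.1--1.2]{LPS}, and \cite[Section~2]{Pattern} for
this one-sided form. One passes between values of $m$ by adding
multiples of $z_1(z_1+1)/2$.

The boundary $\partial\Gamma$ consists of the matrices $A_T$ with
$T\in\GG$ and the matrices
\begin{equation}\label{cone}
 A_D-s\,\xi\otimes\xi,\qquad D\in\PP,\quad 0\le s\le r_D,\quad|\xi|=1 .
\end{equation}
Their traces lie in $[m,m+1]$. If $A'\prec A\in\Gamma$, then
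$A'\in\inte\Gamma$. Consequently
\begin{equation}\label{det}
 \det(A-A')\le0\qquad(A,A'\in\partial\Gamma).
\end{equation}

\paragraph{The equation.}
A function with locally bounded Laplacian is locally in $W^{2,p}$ for
all finite $p$. It is therefore $C^1$ and twice differentiable almost
everywhere. Call it a \emph{solution} if its Hessian lies in
$\partial\Gamma$ almost everywhere. We need the usual comparison
principle \cite{PS,Apollonian}.

\begin{lemma}\label{lem:compare}
Let $G$ be bounded and open, and let $V,W\in C(\overline G)$ have
locally bounded Laplacians in $G$. If $\nabla^2V\notin\inte\Gamma$ and
$\nabla^2W\in\Gamma$ almost everywhere, then $V-W$ attains its maximum
on $\partial G$.
\end{lemma}

\begin{proof}
Otherwise the Alexandrov--Bakelman--Pucci estimate gives
$\nabla^2V\prec\nabla^2W$ on a set of positive measure. There
$\nabla^2V\in\inte\Gamma$.
\end{proof}

A locally uniform limit $V$ of solutions is again a solution. Its
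Laplacian is bounded. At a point $x$ of twice differentiability choose
$t$ with $\nabla^2V(x)+tI\in\partial\Gamma$. If $t\ne0$, then $V$ minus
a suitable quadratic with this Hessian has a strict local extremum at
$x$, and the approximating solutions violate Lemma~\ref{lem:compare}.

By \cite{PS} and \cite[Theorem~9.2]{Bou}, the functions
$n^{-1}u_n(\sqrt n\,x)$ converge locally uniformly on
$\R^2\setminus\{0\}$ to a function $U\ge0$ with bounded support.
Since $\D u_n+n\delta_0$ is uniformly bounded, the argument of
\cite[Lemma~3.1]{PS} shows that $U+(2\pi)^{-1}\log|x|$ has bounded
Laplacian on $\R^2$. Put
\[
 U(0)=+\infty,\qquad\Omega=\{U>0\},\qquad K=\overline\Omega .
\]
Then $\nabla U=0$ outside $\Omega$, and $\nabla U=-x/(2\pi|x|^2)+O(1)$
near the source. The first two assertions of the next lemma are proved
as in \cite{PS}.

\begin{lemma}\label{lem:limit}
We have $\nabla^2U\in\Gamma$ almost everywhere, and $U$ is a solution in
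$\Omega\setminus\{0\}$. Moreover $n^{-1/2}S_n\to K$ in Hausdorff distance.
\end{lemma}

\begin{proof}
Let $U$ be twice differentiable at $x\ne0$. Since $\D u_n\le m+1$,
\cite[Lemma~4.1]{PS} supplies a function satisfying \eqref{witness} with
$A=\nabla^2U(x)-\eps I$, for every $\eps>0$. Thus $\nabla^2U(x)\in\Gamma$.

Suppose that $U(x)>0$ and $\nabla^2U(x)+4\eps I\in\Gamma$. Take $g$ as
in \eqref{witness} for this matrix, with $g(0)=0$. Let $z_n,p_n$ be
lattice points nearest to $\sqrt n\,x$ and $\sqrt n\,\nabla U(x)$, and set
\[
 g_n(z)=u_n(z_n)-1+p_n\cdot(z-z_n)+g(z-z_n).
\]
For small fixed $\delta$ we have $g_n\ge u_n+\eps|z-z_n|^2-o(n)$ on the
ball $|z-z_n|\le2\delta\sqrt n$. For large $n$, then, $g_n$ is positive
on this ball and exceeds $u_n$ where $|z-z_n|\ge\delta\sqrt n$.
Replacing $u_n$ by $\min(u_n,g_n)$ on the ball gives an integer function
$v\ge0$ with $n\delta_0+\D v\le m+1$ and $v(z_n)<u_n(z_n)$. The least
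action principle \cite{FLP} says that every such $v$ dominates $u_n$.
This contradiction proves $\nabla^2U(x)\in\partial\Gamma$.

Every point of $K$ is a limit of points of $n^{-1/2}S_n$. For the
converse, $I/2\in\Gamma$ because $m\ge1$. The corresponding $g$ tends to
infinity, so after a translation we may assume $g\ge g(0)=0$. If
$z_n/\sqrt n\to x\notin K$, then $u_n=o(n)$ on a ball as above. The same
replacement with $g_n(z)=g(z-z_n)$ gives $u_n(z_n)=0$ for large $n$.
\end{proof}

Lemma~\ref{lem:compare} applies with $W=U$ even if $0\in\overline G$,
since we can remove a small disk on which $U$ is large. With $V=U$ it has
the following consequence.

\begin{lemma}\label{lem:connected}
If $Z\ge0$ has bounded Laplacian on $\R^2$ and $\nabla^2Z\in\Gamma$
almost everywhere, then $\{U>Z\}$ is a connected open set containing
the source.
\end{lemma}

\begin{proof}
A component avoiding the source would be a bounded open subset of
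$\Omega\setminus\{0\}$ with $U=Z$ on its boundary. This contradicts
Lemma~\ref{lem:compare}.
\end{proof}

\paragraph{A bound on the gradient.}
The next lemma uses the fact that there is only one source.

\begin{lemma}\label{lem:gradient}
Let $Q=mI$, or let $Q=A_D$ be positive definite with $D\in\PP$. If
$x\in\Omega\setminus\{0\}$ and $p=\nabla U(x)$, then $p\ne0$ and
\begin{equation}\label{gradient}
 p\cdot(x-x')\le p^TQ^{-1}p\qquad\text{for all }x'\in K .
\end{equation}
\end{lemma}

\begin{proof}
Fix a positive definite $A\in\partial\Gamma$ and put
$f(x)=Ax-\nabla U(x)$. We first show that
\begin{equation}\label{omit}
 f(x)\notin A\Omega\qquad(x\in\Omega\setminus\{0\}).
\end{equation}
Let $G=\Omega\setminus\{|x|\le\eps\}$ with $\eps$ small. On
$\partial\Omega$ we have $f=Ax$, while $f=x/(2\pi\eps^2)+O(1)$ on
$|x|=\eps$. The Brouwer degree of $f$ on $G$ is therefore $1-1=0$ at
every point of $A\Omega$. Take a continuous $\eta\ge0$ with compact
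support in $A\Omega$. The degree formula for $W^{1,p}$ maps with $p>2$
\cite{FG} gives
\[
 \int_G\eta(f)\det\nabla f=0 .
\]
By \eqref{det} the integrand is nonpositive. As $\eta$ is arbitrary,
$\det\nabla f=0$ almost everywhere on $G\cap f^{-1}(A\Omega)$.

Now add a small rotation, a device of Kirchheim \cite{Kirchheim}.
For small $\delta>0$ the map $f_\delta(x)=f(x)+i\delta x$ still has
degree zero on the support of $\eta$, and $\eta(f_\delta)$ vanishes
outside $f^{-1}(A\Omega)$. Since $\nabla f$ is symmetric,
$\det\nabla f_\delta=\det\nabla f+\delta^2$. The degree formula becomes
$\delta^2\int_G\eta(f_\delta)=0$. Thus $\eta(f_\delta)\equiv0$, and
letting $\delta\to0$ proves \eqref{omit}.

Some positive multiple of $I$ lies in $\partial\Gamma$, so \eqref{omit}
gives $p\ne0$. It suffices to prove \eqref{gradient} for $x'\in\Omega$.
If it fails for $z=x-x'$, then $P=p\otimes p/(p\cdot z)$ satisfies
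$0\preceq P\prec Q$. Hence $P\in\inte\Gamma$; when $Q=mI$ this holds
because $P$ has rank one, and so has trace less than $m$. Choose $t>0$
with
\[
 A=P+t\,(iz)\otimes(iz)\in\partial\Gamma .
\]
This matrix is positive definite and $Az=p$. Therefore $f(x)=Ax'$,
contrary to \eqref{omit}.
\end{proof}

\paragraph{Convexity and local limits.}
Take $Q=mI$, divide \eqref{gradient} by $|p|$, and let $x$ tend to a
point $x_0\in\partial\Omega$. Then $p\to0$, and any limit $\nu$ of
$-p/|p|$ satisfies $\nu\cdot(x'-x_0)\le0$ on $K$. Thus $\partial\Omega$
misses the open convex hull of $\Omega$, and $\Omega$ is convex.

For $x_0\in\partial K$ consider $U_r(x)=r^{-2}U(x_0+rx)$. These functions
are nonnegative and vanish at $0$. On each fixed ball their Laplacians
are uniformly bounded as $r\to0$. By the Harnack inequality and interior
estimates they have subsequential limits in $C^1_{\rm loc}(\R^2)$, which
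we call \emph{local limits}. A local limit $V\ge0$ has bounded
Laplacian, is a solution in the open tangent cone $\Lambda$ of $K$ at
$x_0$, and vanishes outside $\Lambda$. It inherits \eqref{gradient} with
$x,x'\in\overline\Lambda$. Sending $x'$ to infinity along a ray gives
\begin{equation}\label{dual}
 \nabla V(x)\cdot x'\ge0\qquad(x,x'\in\overline\Lambda).
\end{equation}

\section{The odometer at a corner}\label{sec:corner}
\paragraph{A bridge forces a corner.}
Let $D,D'\in\PP$ touch at $T=\zeta_D+r_D\tau^2$, where $|\tau|=1$. In the
orthonormal basis $e_1=\tau$, $e_2=\pm i\tau$ we have
\begin{equation}\label{frame}
 A_T=\begin{pmatrix}a&b\\b&c\end{pmatrix},\qquad
 A_D=A_T+r_D\,e_2\otimes e_2,\qquad
 A_{D'}=A_T+r_{D'}\,e_1\otimes e_1 ,
\end{equation}
with $a+c=m$. In these coordinates put $\ell_1=ax_1+bx_2$ and
$\ell_2=bx_1+cx_2$. The disks form a bridge exactly when $b^2>ac$ and
$A_D,A_{D'}\succeq0$. In that case $a,c>0$, and we choose the sign of
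$e_2$ so that $b>0$. Define
\begin{equation}\label{model}
 Z(x)=\begin{cases}
  (\ell_1)_+^2/(2a),&x_2\le0,\\
  \frac12x^TA_Tx,&x_1,x_2\ge0,\\
  (\ell_2)_+^2/(2c),&x_1\le0 .
 \end{cases}
\end{equation}
The pieces and their gradients agree where they meet, and $\{Z>0\}$ is
the sector $\{\ell_1>0,\ \ell_2>0\}$. The Hessian of $\ell_1^2/(2a)$ is
the singular matrix $A_T+(b^2/a-c)\,e_2\otimes e_2$, which is the matrix
of the shrunken disk $D$. The same holds for $\ell_2$ and $D'$. Hence
$\nabla^2Z\in\Gamma$ almost everywhere. The vectors $(a,b)$ and $(b,c)$
make an acute angle, so $\nu\mapsto m\nu^2$ maps the outer normals at the
vertex of the sector onto the span.

\begin{lemma}\label{lem:bridge}
Translate the sector $\{Z>0\}$ so that it contains $\Omega$ and the lines
of both its sides support $K$. Then its vertex $x_0$ belongs to $K$.
\end{lemma}

\begin{proof}
Suppose not. For small $\eps>0$ the sets
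$K_j=\{x\in K:\ell_j(x-x_0)\le\eps\}$, $j=1,2$, are disjoint. In
particular the point $x_\eps$ with $\ell_1(x_\eps-x_0)=\ell_2(x_\eps-x_0)=\eps$
is outside $K$. Both sets meet $\Omega$, and $Z_\eps=Z(\cdot-x_\eps)$
vanishes on them. By Lemma~\ref{lem:connected}, a simple polygonal path
in $\{U>Z_\eps\}$ joins $K_1$ to $K_2$. Shorten it so that it meets
them only at its ends. It then crosses $\{Z_\eps>0\}$ from one side to the
other and cuts off a bounded domain $G$ with $x_\eps\in\partial G$.
On $\partial G$ we have $U\ge Z_\eps$. Lemma~\ref{lem:compare} gives
$U\ge Z_\eps>0$ in $G$, so $x_\eps\in K$, a contradiction.
\end{proof}

\paragraph{A homogeneous local limit.}
Directional derivatives of a solution $V$ obey a maximum principle, as
in the classical theory of saddle surfaces (compare \cite{HN}). Indeed,
for linear $\ell$ both $V(\cdot+te)$ and $V+t\ell$ are solutions.
Apply Lemma~\ref{lem:compare} in both directions, divide by $t$, and let
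$t\downarrow0$. We find that $\partial_eV-\ell$ attains its extrema over
any triangle in the domain on the boundary of that triangle. For a local
limit this extends by continuity to triangles in $\overline\Lambda$.

\begin{lemma}\label{lem:homogeneous}
At a corner, some local limit is homogeneous of degree two.
\end{lemma}

\begin{proof}
The local limits form a compact set, invariant under
$V\mapsto V_s=s^{-2}V(s\,\cdot)$. Birkhoff's recurrence theorem gives a
local limit $V$ and a sequence $s_j\to0$ with $V_{s_j}\to V$.

Fix $e$ and call a ray from $0$ in $\overline\Lambda$ good if
$\partial_eV$ is linear on it. Good rays form a closed set containing
both sides of $\Lambda$. We must show that all rays are good. Otherwise
two good rays bound a sector with no good ray inside. Its opening is
less than $\pi$, so for some linear $\ell$ the function
$g=\partial_eV-\ell$ vanishes on both. Changing signs if necessary,
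assume that $g$ is positive somewhere in the sector.

Let $J$ be a segment joining nonzero points of the two rays. On $J$ put
$g_s(x)=g(sx)/s$, and let $\widehat g_s$ be the least concave majorant of
$g_s$. An affine majorant of $g_s$ extends to a linear function on the
plane. This function dominates $g$ on the boundary of the triangle with
vertex $0$ and base $sJ$, and hence inside it. So $\widehat g_s$ is
nondecreasing in $s$. Since $g_{ss_j}\to g_s$ uniformly, $\widehat g_s$
equals its limit at $s=0$ and does not depend on $s$.

The first maximum point of $\widehat g_s$ along $J$ is also a maximum
point of $g_s$, with the same positive value. The ray through it is
therefore good and lies inside the sector, a contradiction.
\end{proof}

\paragraph{Every corner comes from a bridge.}

\begin{lemma}\label{lem:classify}
A homogeneous local limit at a corner is the function \eqref{model} of
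some bridge.
\end{lemma}

\begin{proof}
In polar coordinates write $V=r^2F(\theta)$ on
$\Lambda=\{\theta_0<\theta<\theta_1\}$, where $\theta_1-\theta_0<\pi$.
Note that $V$ is not a single quadratic form on $\Lambda$, since
$\D V\ge m$ and $\nabla V$ vanishes on two independent rays. Put
\[
 \rho=F''+4F-m\in[0,1],\qquad \zeta=(4F-m+2iF')e^{2i\theta}.
\]
The curve $\zeta$ is Lipschitz, and differentiation gives
\[
 V(e^{i\theta})=\tfrac12e^{i\theta}\cdot M(m,\zeta)e^{i\theta},\qquad
 \zeta'=2i\rho e^{2i\theta},\qquad
 \nabla^2V=M(m+\rho,\zeta-\rho e^{2i\theta}).
\]
Thus $\nabla^2V=A_{E(\theta)}$, where $E(\theta)$ is the disk of radius
$\rho$ whose boundary passes through $\zeta$ with outer normal
$e^{2i\theta}$. The equation says that for almost every $\theta$ either
$E(\theta)$ is a point of $\GG$, or $E(\theta)$ lies in a disk of $\PP$
and touches its boundary. At the ends $\zeta(\theta_j)=-me^{2i\theta_j}$,
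so the curve joins two distinct points of $\partial\B$.

Say that $D\in\PP$ is \emph{active} at $\theta$ if
$\zeta(\theta)=\zeta_D+r_De^{2i\theta}$. Set $W_D=\frac12x^TA_Dx-V$.
This function vanishes on the ray $\theta$ if $D$ is active there, and is
positive on it if $\zeta(\theta)\in\inte D$.

\emph{The curve enters a disk only at its ends.}
Take a maximal open subinterval of $(\theta_0,\theta_1)$ on which $\zeta$
is interior to some $D\in\PP$. There $W_D=\frac12r^2N(\theta)^2$ with
$N>0$, and \eqref{cone} gives
\[
 0=\det\nabla^2W_D=N^3(N+N'').
\]
So $V$ is quadratic on this sector, and $E(\theta)$ is a fixed smaller
disk internally tangent to $D$. The point $\zeta$ runs around it with
angular speed two, and cannot meet $\partial D$ twice in time less than
$\pi$. The interval must therefore end at $\theta_0$ or at $\theta_1$.
It cannot end at both, and $D$ is active at its other end.
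Removing these at most two intervals leaves an interval $[\alpha,\beta]$
on which $\zeta\in\GG$. At almost every point of $[\alpha,\beta]$ with
$\rho>0$, the disk of $\PP$ containing $E(\theta)$ is active. Some disk is
active somewhere, for otherwise $V$ would be quadratic.

\emph{Leaving a largest disk takes a right angle.}
Let $J\subset[\alpha,\beta]$ be a closed interval and $D$ a largest disk
active somewhere on $J$. Let $[\alpha',\beta']$ be a component of the set
of times in $J$ at which $D$ is active. We claim that $\zeta$ is constant
on each of
\begin{equation}\label{pause}
 J\cap[\alpha'-\pi/2,\alpha'],\qquad J\cap[\beta',\beta'+\pi/2].
\end{equation}
By symmetry consider the second interval. We have $\rho\le r_D$ on $J$.
For $\eta=(\zeta-\zeta_D)e^{-2i\theta}$ one computes
\[
 \eta(\beta')=r_D,\qquad (|\eta|^2)'=4\rho\im\eta,\qquad
 \im\eta(\theta)=-2\int_{\beta'}^\theta(r_D-\rho(s))\cos2(\theta-s)\,ds .
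\]
By the choice of $\beta'$, the last expression is negative just after
$\beta'$. Also $|\eta|\ge r_D$, because $\zeta\in\GG$. Hence $\rho=0$
for as long as $\im\eta<0$. During that time
$\eta=r_De^{-2i(\theta-\beta')}$, whose imaginary part stays negative
until $\beta'+\pi/2$. This proves the claim.

While $\zeta$ rests at a point of $\partial D$, the only other disk that
can become active is one tangent to $D$ there. This happens exactly at
distance $\pi/2$ from $[\alpha',\beta']$. Apply the claim to
$J=[\alpha,\beta]$. The part $J'$ of $J$ outside
$(\alpha'-\pi/2,\beta'+\pi/2)$ is empty or is a single closed interval
shorter than $\pi/2$. If no disk is active on $J'$, then $\zeta$ rests
there too. Otherwise apply the claim once more, to $J'$. Exchanging the
names of the disks if necessary, we are left with two possibilities.
\begin{enumerate}
\item[(1)] $E(\theta)\subset D$ for almost all $\theta$.
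\item[(2)] Two disks $D,D'\in\PP$ touch at $T$ and are active at
$\theta_*$ and $\theta_*+\pi/2$ respectively. Almost everywhere,
$E(\theta)\subset D$ before these times, $E(\theta)=\{T\}$ between them,
and $E(\theta)\subset D'$ after them.
\end{enumerate}

\emph{The first case is impossible.}
Here $D$ contains two points of $\partial\B$, so $A_D\succ0$ and $W_D$
is convex on the plane. It vanishes on a ray with some direction $e$.
A convex function bounded on a ray is everywhere nonincreasing in the
direction of that ray. Thus $A_De\cdot x\le0$ for all $x\notin\Lambda$,
although the complement of $\Lambda$ is larger than a half-plane.

\emph{The second case is a bridge.}
Use the coordinates \eqref{frame} in which the middle sector is the
positive quadrant. Each of $D,D'$ contains an end of the curve, so
$A_D,A_{D'}\succeq0$. On $\{x_2\le0\}$ the function $W_D$ is convex and
vanishes along the positive $x_1$-axis. Hence $\partial_1W_D\le0$ on this
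half-plane. Outside $\Lambda$ that derivative is $\ell_1$. Arguing in the
same way with $D'$, we get
\begin{equation}\label{sides}
 \{x_2\le0,\ \ell_1>0\}\subset\Lambda,\qquad
 \{x_1\le0,\ \ell_2>0\}\subset\Lambda .
\end{equation}
On the other hand $\ell_j(x)=\nabla V(e_j)\cdot x$ is nonnegative on
$\Lambda$ by \eqref{dual}. In particular $a,b,c\ge0$. If $\ell_1\equiv0$,
then $\ell_2=mx_2$ and $\Lambda$ contains a half-plane by \eqref{sides}.
So $\ell_1\not\equiv0$, and likewise $\ell_2\not\equiv0$. It follows that
$\Lambda=\{\ell_1>0,\ \ell_2>0\}$. This is not a half-plane, so
$b^2\ne ac$. At the point $(b+c,-a-b)$ we have $\ell_1=-\ell_2=ac-b^2$,
which contradicts \eqref{sides} if $ac>b^2$. Hence $b^2>ac$ and the
disks form a bridge.

Finally, on $\{x_2\le0,\ \ell_1\ge0\}$ the derivative $\partial_1W_D$ is
nonpositive, nondecreasing in $x_1$, and zero where $\ell_1=0$. It
therefore vanishes, which gives $V=\ell_1^2/(2a)$. The other side is
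treated identically.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:main}(ii).}
By Lemmas~\ref{lem:homogeneous} and \ref{lem:classify}, the normals at a
corner map onto a span. By Lemma~\ref{lem:bridge}, every span lies in one
of these images. Since $K=-K$ and the arcs of normals at different
corners have disjoint interiors, two images coincide or have disjoint
interiors. They are therefore exactly the maximal spans.\hfill$\square$

\medskip
If the shrunken disks have radii $s$ and $s'$, then \eqref{model} gives
$\sin^2\alpha=ss'/((m+s)(m+s'))$ for the opening $\alpha$ of the corner.
Since $s,s'\le1$, this agrees with Shmalo's bound.

\section{The odometer along a supporting line}\label{sec:segment}
If $m\nu^2$ is interior to a span, the supporting line with normal $\nu$
meets $K$ only at a corner. We now prove the two remaining assertions of
Theorem~\ref{thm:main}(i).

\paragraph{A tangent disk gives a segment.}
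Let $D\in\PP$ be externally tangent to $\B$ at a point $m\nu^2$ that is
not interior to a span. Put $\lambda=m+r_D$, so that
$A_D=\lambda\,\nu\otimes\nu$. If $\mu>\lambda$, then
$\mu\,\nu\otimes\nu\notin\Gamma$, because $\mu\nu^2$ is at distance less
than $\mu-m$ from $(m+2r_D)\nu^2\in\GG$.

Suppose that the supporting line with normal $\nu$ meets $K$ in a single
point $x_0$. Choose a local limit $V=\lim U_{r_j}$ at $x_0$, homogeneous
if $x_0$ is a corner. Write
\[
 d(x)=-\nu\cdot x,\qquad w=V-\tfrac\lambda2d^2,\qquad
 H=\{|x|=1,\ d\ge0\}.
\]

\begin{lemma}\label{lem:arc}
If $P\in H$ and $w(P)\ge0$, then $w$ vanishes on an arc of length less
than $\pi$, possibly a single point, joining $P$ to an end of $H$.
\end{lemma}

\begin{proof}
If $x_0$ is not a corner, then $\Lambda=\{d>0\}$, and \eqref{dual} shows
that $V$ depends only on $d$. Its second derivative is at most $\lambda$.
So $w$ is a nonincreasing function of $d\ge0$ that vanishes at $d=0$.
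Take the arc from $P$ to a nearest end.

At a corner $V$ is given by \eqref{model}, and $\nu$ is an end of the arc
of normals. Say $d$ is a multiple of $\ell_1$. The shrunken disk touching
$\B$ at $m\nu^2$ overlaps $D$. So $D$ belongs to the bridge, and it needs
no shrinking. Thus $\frac\lambda2d^2=\ell_1^2/(2a)$. Within $\{d>0\}$ we
get $w=0$ for $x_2\le0$ and $w<0$ for $x_2>0$. Indeed, $w=-r_Dx_2^2/2$ in
the positive quadrant, while $\ell_2/\sqrt c<\ell_1/\sqrt a$ when
$x_1\le0<x_2$. The assertion follows.
\end{proof}

Let $K_j=(K-x_0)/r_j$. Since $K_j\cap\{d\le0\}=\{0\}$, we can choose
$\eps_j\downarrow0$ with
\begin{equation}\label{cap}
 K_j\cap\{d\le\eps_j\}\subset\{|x|<1/j\}.
\end{equation}
By Lemma~\ref{lem:connected}, the set
$\{U_{r_j}>\frac\lambda2(d-\eps_j)_+^2\}$ connects this cap to the
rescaled source, which is outside the unit disk for large $j$. It
therefore contains a simple path $\gamma_j$ that crosses
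$\{|x|<1,\ d>\eps_j\}$, from a point of the chord within $1/j$ of the
origin to a point $P_j$ of the circle. Pass to a subsequence with
$P_j\to P$. Then $w(P)\ge0$. Let $J$ be the arc given by
Lemma~\ref{lem:arc}. It is shorter than $\pi$, so there are a unit vector
$e$ and a number $\delta>0$ with $e\cdot x\ge3\delta$ on $J$.

The path $\gamma_j$ cuts off a domain $G_j$ bounded by $\gamma_j$, a part
of the chord, and a circular arc converging to $J$. Consider
\[
 \Phi_j(x)=\frac\lambda2(d-\eps_j)^2-\frac{r_D}2(e\cdot x-\delta)_+^2 .
\]
This is a solution by \eqref{cone}. It is nonpositive on the chord and
lies below $U_{r_j}$ on $\gamma_j$. On the circular arc
$U_{r_j}-\Phi_j\ge r_D\delta^2/2-o(1)$, since $w=0$ on $J$.
Lemma~\ref{lem:compare} gives $U_{r_j}\ge\Phi_j$ in $G_j$ for large $j$.
In particular $U_{r_j}>0$ on $G_j\cap\{|x|<\delta\}$. The closed set
$K_j$ then contains a point of the chord with $|x|=\delta/2$, contrary
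to \eqref{cap}. So the supporting line meets $K$ in a segment.

\paragraph{The gradient near a segment.}
Now suppose that $\partial K$ contains a segment with normal $\nu$ and
midpoint $x_0$, but no disk of $\PP$ is externally tangent to $\B$ at
$m\nu^2$. We will reach a contradiction. First choose a matrix
\[
 Q=\lambda\,\nu\otimes\nu+s\,\xi\otimes\xi
\]
to use in Lemma~\ref{lem:gradient}. If $m\nu^2\in\GG$, take $Q=mI$,
$\lambda=s=m$ and $\xi=i\nu$. If $m\nu^2$ is interior to $D\in\PP$, then
$A_D\succ m\,\nu\otimes\nu$. Take $Q=A_D$, and let $\lambda>m$ be the
largest number with $\lambda\,\nu\otimes\nu\preceq A_D$. This determines
a unit vector $\xi\ne\pm\nu$ and a number $s$, and comparing traces gives
$0<s<r_D$.

Introduce affine coordinates and an error term by
\[
 d=-\sqrt\lambda\,\nu\cdot(x-x_0),\qquad y=\sqrt s\,\xi\cdot(x-x_0),
 \qquad w=U-\tfrac12d^2 .
\]
For some $L>0$ the segment contains $\{d=0,\ |y|\le L\}$. There $w$ and
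$\nabla w$ vanish. In these coordinates $Q$ is the identity. Taking
$x'=(0,\pm L)$ in \eqref{gradient} and substituting $U_d=d+w_d$ gives
\begin{equation}\label{flow}
 d\,w_d-y\,w_y+w_d^2+w_y^2\ge L|w_y|\qquad\text{in }\Omega\setminus\{0\}.
\end{equation}
In particular
\begin{equation}\label{strip}
 U_d\,w_d\ge\tfrac L4|w_y|\qquad
 \text{wherever }|y|\le L/2\text{ and }|w_y|\le L/4 .
\end{equation}
For small $d_0$ the box $0<d\le d_0$, $|y|\le L/2$ lies in
$\Omega\setminus\{0\}$, and $|U_d|,|U_y|\le L/4$ on it. At a zero of
$U_d$ in the box, \eqref{strip} would give $\nabla U=0$, which
Lemma~\ref{lem:gradient} excludes. So $U_d$ has constant sign, and it is
positive because $U>0$. We conclude that
\begin{equation}\label{mono}
 w_d\ge|w_y|,\qquad w\ge0\qquad(0\le d\le d_0,\ |y|\le L/2).
\end{equation}

\paragraph{Directions inside a disk.}
Assume that $m\nu^2\in\inte D$. We claim that if $w\ge0$ on a box
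$[0,d_1]\times[-L/2,L/2]$ avoiding the source, then $w=0$ on that box.
Otherwise $w>0$ on some segment $\{d_2\}\times[y_0-\delta,y_0+\delta]$ in
it. Choose $\kappa>0$ with $s(1+2\kappa)\le r_D$, and put
\[
 \phi=\eps d-\kappa(y-y_0)^2 .
\]
In the original coordinates $\frac12d^2+\phi$ has Hessian
$A_D-s(1+2\kappa)\,\xi\otimes\xi\in\partial\Gamma$. For small $\eps>0$ we
have $\phi\le w$ on the boundary of $[0,d_2]\times[y_0-\delta,y_0+\delta]$.
Lemma~\ref{lem:compare} gives $w(d,y_0)\ge\eps d$, whereas
$\nabla w(0,y_0)=0$. This proves the claim.

By \eqref{mono}, $w$ vanishes on the box of height $d_0$. Since $K$ is
bounded, there is a largest height $d_*$ up to which it vanishes. The top
side of that box lies in $\Omega\setminus\{0\}$, and there $\nabla w=0$ and
$U_d=d_*>0$. By \eqref{strip}, $w_d\ge0$ slightly above this side. So
$w\ge0$ on a taller box, and the claim contradicts the choice of $d_*$.

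\paragraph{The remaining directions, proof of Theorem~\ref{thm:main}(i).}
Assume that $m\nu^2\in\GG$. Then
\[
 \liminf_{t\downarrow0}t^{-1}\dist\bigl((m+t)\nu^2,\GG\bigr)<1 .
\]
This is clear if the ray meets $\GG$ for arbitrarily small $t>0$.
Otherwise the ray enters a disk of $\PP$ at $m\nu^2$. It does not point at
the center, because the disk is not externally tangent to $\B$, and the
limit is the cosine of a nonzero angle.

Choose $\kappa\in(0,1)$ so that $(1-\kappa)/(1+\kappa)$ exceeds this lower
limit, and $0<d_1\le d_0$ so that $2d_1^2\le\kappa L^2/16$. Put
\[
 \phi=\eps(d^2+d_1d-\kappa y^2),\qquad t=2m\eps(1+\kappa).
\]
In the original coordinates $\frac12d^2+\phi$ has Hessian
$M\bigl(m+\frac{1-\kappa}{1+\kappa}t,\,(m+t)\nu^2\bigr)$. This lies outside
$\inte\Gamma$ for a sequence $\eps\downarrow0$. On the bottom and lateral
sides of $[0,d_1]\times[-L/4,L/4]$ we have $\phi\le0\le w$. If $w$ were
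positive on the whole top side, comparison would give
$w(d,0)\ge\eps d_1d$, which is impossible. Hence $w(d_1,y_1)=0$ for some
$|y_1|\le L/4$. By \eqref{mono}, $w$ vanishes on the triangle
$\{d>0,\ |y-y_1|<d_1-d\}$.

Let $O$ be an open disk with closure in this triangle. Move it along
hyperbolas, setting
\[
 O_t=\{(e^{-\sigma}d,e^\sigma y):(d,y)\in O,\ 0\le\sigma\le t\}.
\]
These sets are open and connected, and for large $t$ they leave $K$.
Thus there is a largest $t_*\ge0$ with $w=0$ on $O_{t_*}$. The closure of
$O_{t_*}$ is a compact subset of $\Omega\setminus\{0\}$ on which
$\nabla w=0$. In a neighborhood of it we have $d\,w_d-y\,w_y\ge0$.
Indeed, where this expression is negative, \eqref{flow} reads
\[
 |d\,w_d-y\,w_y|+L|w_y|\le w_d^2+w_y^2 .
\]
The left side is at least a fixed positive multiple of $|\nabla w|$, so
this cannot hold when $\nabla w$ is small and nonzero.

It follows that $w\le0$ on $O_t$ for some $t>t_*$. But $w$ is subharmonic
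there, since $\D U\ge m=\lambda$. The strong maximum principle gives
$w=0$ on $O_t$, contrary to the choice of $t_*$. This completes the proof
of Theorem~\ref{thm:main}.\hfill$\square$

\section{Counting segments and corners}\label{sec:count}
We deduce Corollary~\ref{cor:count} from the geometry of the packing.

\paragraph{Rational directions.}
The normal of a segment spans the range of a rational matrix $A_D$.
At a bridge the matrices $A_T$ and $A_D$ are rational. The directions
$e_1,e_2$ in \eqref{frame} are then rational, and so are the directions
$A_Te_1,A_Te_2$ normal to the sides of the corner. This proves (a).

Suppose that $D_0\in\PP$ is externally tangent to $\B$ at an interior
point of a span. Then $D_0$ lies in the curvilinear triangle under the
bridge $D,D'$, and is no larger than its inscribed disk. Descartes'
formula gives
\[
 r_{D_0}^{-1/2}>r_D^{-1/2}+r_{D'}^{-1/2}\ge2 .
\]
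So for a given tangent disk only finitely many bridges need checking,
and a tangent disk of radius $1$ or $1/4$ always gives a segment.

If $m+1=k(p^2+q^2)$ and $\nu$ is the direction of $(p,q)$, then
\[
 (m+1)\nu^2=k(p^2-q^2)+2kpq\,i\in m+1+2\Z[i].
\]
The unit disk with this center is externally tangent to $\B$ at
$m\nu^2$. For odd $h$ this covers the diagonals. For even $h$, the only
disks containing $mi$ have centers $\pm1+mi$, and they are not tangent to
$\B$ there. This proves (b).

\paragraph{A periodic picture near the axis.}
The only disk in $\{\re\zeta\ge m\}$ that meets $\B$ has center $m+1$.
It touches the disks of $\{\re\zeta\le m\}$ only at $m$, so it belongs to
no bridge. Neither does the disk with center $m-1$, which lies in $\B$.
Thus no span contains $m$. Also, the triangle under a bridge lies in the
convex hull of three centers with $\re\zeta<m$. It therefore misses the
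line $\re\zeta=m$.

Apply the map $\omega=2i/(m-\zeta)$. This line becomes the real axis,
$\B$ becomes $\{\im\omega\ge1/m\}$, and the disk with center $m-1$ becomes
$\{\im\omega\ge1\}$. The other disks of the strip $m-2\le\re\zeta\le m$
become the Apollonian packing of $0\le\im\omega\le1$ generated by the Ford
disks, with the Ford disk at $0$ omitted. Away from that disk the picture
is invariant under $\omega\mapsto\omega+1$.

Label a disk in the $\omega$-plane by $(k,t)$ if it has curvature $k$ and
its center has height $t/k$. Its top has height $(t+1)/k$, and two tangent
disks touch at height $(t+t')/(k+k')$. The Ford disk at a reduced fraction
$p/q$ has label $(2q^2,1)$, and the lower half-plane has label $(0,-1)$.
The two disks tangent to three mutually tangent ones have labels adding
up to twice the sum of the three labels \cite{LMW}. For coprime $q,q'$
there are mutually tangent Ford disks with denominators $q,q',q+q'$,
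and the disk they enclose has label
\begin{equation}\label{inner}
 \bigl(8(q^2+qq'+q'^2),\,7\bigr).
\end{equation}

If $m=q^2$, the Ford disks with denominator $q$ are externally tangent to
the image of $\B$. They touch the real axis, so they lie under no bridge.
If $m=q^2+qq'+q'^2$, the disks \eqref{inner} are externally tangent to it.
Each of them touches a Ford disk with denominator $q+q'$, which misses the
image of $\B$ and so belongs to no bridge. If the first disk lay under a
bridge, then this Ford disk would lie under it too, which is impossible.
Periodicity now proves (c).

\paragraph{Infinitely many corners.}
One bridge in the periodic picture gives a sequence of spans converging
to $m$. No span contains $m$, so there are then infinitely many maximal
spans. It remains to find one bridge for each $m\ne2,5$.

Put $q=\lfloor\sqrt m\rfloor$. For $q\ge2$, tangent Ford disks with
denominators $q$ and $q-1$ form a bridge when $m<q^2+(q-1)^2$. This holds
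for $m=4$, for $9\le m\le12$, and for all $m\ge16$. The other values are
covered by the following pairs.
\[
\begin{array}{c|c|c|c}
 m&\text{labels}&\text{lower of the two tops}&\text{height of contact}\\ \hline
 1&(2,1),\ (2,1)&1&1/2\\
 3&(2,1),\ (24,7)&1/3&4/13\\
 6&(2,1),\ (192,31)&1/6&16/97\\
 7&(2,1),\ (56,7)&1/7&4/29\\
 8&(2,1),\ (144,17)&1/8&9/73\\
 13,14,15&(18,1),\ (104,7)&1/13&4/61
\end{array}
\]
The labels ending in $7$ as a single digit come from \eqref{inner}. For
the other two, start from the mutually tangent disks
$(2,1),(8,1),(18,1),(56,7)$. Replacing $(8,1)$ by the other disk tangent to
the remaining three gives $(144,17)$. Replacing instead $(18,1)$ and then
$(56,7)$ gives $(114,17)$ and $(192,31)$.

\paragraph{The two exceptional heights.}
The packing is symmetric in both coordinate axes. For $m=2$ the line
$\im\omega=1/2$ passes through the contact points of consecutive Ford
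disks with denominator one. So $\partial\B\setminus\{\pm2\}$ is covered
by two chains of disks that cross it and touch one another only on
$\partial\B$. The only other disks meeting $\partial\B$ are the four that
contain $\pm2$. There are no bridges, and the external tangencies are at
$\pm2$. Each point of $\partial\B$ corresponds to two normals, so $K$ has
four segments and no corners.

For $m=5$ follow $\partial\B$ from $5$ to $5i$. The line $\im\omega=1/5$
passes through the contact points of the Ford disks with denominators
one and two. These disks cover the arc as far as $3+4i$, and none of their
mutual contacts is outside $\B$. The unit disk with center $2+4i$ covers
the next arc, up to $(7+24i)/5$. There it touches the disk $D_1$ with
center $5/4+5i$ and radius $1/4$. Let $D_2$ be the disk with center
$3/4+5i$ and radius $1/4$, and let $D_3$ be the unit disk with center $6i$.
Among the disks just listed, the bridges are $D_1,D_2$ and $D_2,D_3$.
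By \eqref{frame} their spans correspond to the disjoint arcs of normals
\[
 \text{from }(5,4)\text{ to }(6,5),\qquad\text{from }(8,7)\text{ to }(1,1).
\]
Apart from the disks containing $5$ and the disk with center $4i$, which
lies in $\B$, every unlisted disk meets this quarter of $\partial\B$ only
in the interiors of the two spans. It can neither give a segment nor
contain an end of a maximal span. By symmetry there are eight maximal
spans, and condition (i) holds exactly at $\pm5$ and $\pm5i$. So $K$ has
sixteen corners and eight segments, which proves (d).\hfill$\square$

\begin{thebibliography}{99}
\small
\setlength{\parsep}{0pt}
\setlength{\itemsep}{3pt}
\bibitem{AS} H. Aleksanyan, H. Shahgholian,
\emph{Discrete balayage and boundary sandpile},
J. Anal. Math. \textbf{138} (2019), 361--403.

\bibitem{BTW} P. Bak, C. Tang, K. Wiesenfeld,
\emph{Self-organized criticality: an explanation of the $1/f$ noise},
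Phys. Rev. Lett. \textbf{59} (1987), 381--384.

\bibitem{Bou} A. Bou-Rabee,
\emph{Convergence of the random Abelian sandpile},
Ann. Probab. \textbf{49} (2021), 3168--3196.
\url{https://arxiv.org/abs/1909.07849}.

\bibitem{Dhar} D. Dhar,
\emph{Self-organized critical state of sandpile automaton models},
Phys. Rev. Lett. \textbf{64} (1990), 1613--1616.

\bibitem{FS} W. M. Feldman, C. K. Smart,
\emph{A free boundary problem with facets},
Arch. Ration. Mech. Anal. \textbf{232} (2019), 389--435.
\url{https://arxiv.org/abs/1711.00965}.

\bibitem{FLP} A. Fey, L. Levine, Y. Peres,
\emph{Growth rates and explosions in sandpiles},
J. Stat. Phys. \textbf{138} (2010), 143--159.

\bibitem{FeyRedig} A. Fey-den Boer, F. Redig,
\emph{Limiting shapes for deterministic centrally seeded growth models},
J. Stat. Phys. \textbf{130} (2008), 579--597.

\bibitem{FG} I. Fonseca, W. Gangbo,
\emph{Degree Theory in Analysis and Applications},
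Oxford University Press, 1995.

\bibitem{HN} P. Hartman, L. Nirenberg,
\emph{On spherical image maps whose Jacobians do not change sign},
Amer. J. Math. \textbf{81} (1959), 901--920.

\bibitem{HLMMPW} A. E. Holroyd, L. Levine, K. M\'esz\'aros,
Y. Peres, J. Propp, D. B. Wilson,
\emph{Chip-firing and rotor-routing on directed graphs},
in \emph{In and Out of Equilibrium 2}, Progress in Probability
\textbf{60}, Birkh\"auser, 2008, 331--364.

\bibitem{Kalinin} N. Kalinin,
\emph{Straight boundary segments in the limiting shapes of Abelian sandpiles},
preprint, 2026. \url{https://arxiv.org/abs/2611.38060}.

\bibitem{Kirchheim} B. Kirchheim,
\emph{Rigidity and geometry of microstructures},
Lecture Notes 16, Max Planck Institute for Mathematics in the Sciences,
Leipzig, 2003.

\bibitem{LMW} J. C. Lagarias, C. L. Mallows, A. R. Wilks,
\emph{Beyond the Descartes circle theorem},
Amer. Math. Monthly \textbf{109} (2002), 338--361.

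\bibitem{Apollonian} L. Levine, W. Pegden, C. K. Smart,
\emph{Apollonian structure in the Abelian sandpile},
Geom. Funct. Anal. \textbf{26} (2016), 306--336.
\url{https://arxiv.org/abs/1208.4839}.

\bibitem{LPS} L. Levine, W. Pegden, C. K. Smart,
\emph{The Apollonian structure of integer superharmonic matrices},
Ann. of Math. \textbf{186} (2017), 1--67.
\url{https://arxiv.org/abs/1309.3267}.

\bibitem{LP} L. Levine, Y. Peres,
\emph{Strong spherical asymptotics for rotor-router aggregation and
the divisible sandpile},
Potential Anal. \textbf{30} (2009), 1--27.

\bibitem{PS} W. Pegden, C. K. Smart,
\emph{Convergence of the Abelian sandpile},
Duke Math. J. \textbf{162} (2013), 627--642.
\url{https://arxiv.org/abs/1105.0111}.

\bibitem{Pattern} W. Pegden, C. K. Smart,
\emph{Stability of patterns in the Abelian sandpile},
Ann. Henri Poincar\'e \textbf{21} (2020), 1383--1399.
\url{https://arxiv.org/abs/1708.09432}.

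\bibitem{Shmalo} Y. Shmalo,
\emph{Corner angles of sandpile aggregates on a background of holes},
preprint, 2026. The result is quoted here from \cite{Kalinin}.
\end{thebibliography}
\end{document}
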